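\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sn}{\mathfrak{S}_n}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Projective central powers of nilpotent groups]{Projective central powers of 2-step nilpotent groups}
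\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the central product of a large even number of copies of any finitely
generated 2-step nilpotent group is the fundamental group of a smooth complex projective
surface. The number of copies needed depends only on the first Betti number. We also show
that all lattices in complex and quaternionic Heisenberg groups of large dimension are
projective. For central quotients of a product of at most 68 three-dimensional Heisenberg
groups we solve the Serre problem completely: such a group is K\"ahler if and only if an
associated configuration of points lies on an ellipsoid.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}
\label{sect:intro}

A group is \textit{K\"ahler} if it is the fundamental group of a compact K\"ahler manifold,
and \textit{projective} if the manifold can be chosen projective. In the second case it can
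be chosen to be a surface, by the Lefschetz theorem. The Serre problem asks which groups
occur. K\"ahler groups are $1$-formal \cite{DGMS}; see \cite{ABC} for a general account.
For nilpotent groups, M\u acinic \cite{M} studied this condition together with its higher
analogues, and related them to the cohomology ring and to resonance.

Much less is known about existence. The Heisenberg group $\HH_k$, of rank $2k+1$, is
projective for $k\ge 4$ and is not K\"ahler for $k\le 3$; see Sommese--Van de Ven \cite{SV},
Campana \cite{C} and Carlson--Toledo \cite{CT}. The non-abelian nilpotent examples recorded
in the surveys \cite{Cl} and \cite{Ar} are central extensions of abelian groups by $\Z$, and
products of these. The problem of finding either more examples or more constraints is
raised in \cite{Ar}. We do both, for 2-step nilpotent groups.

The group $\HH_k$ is obtained from $k$ copies of $\HH_1$ by identifying their centers. In the
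same way, any 2-step nilpotent group $G$ has \textit{central powers}
\begin{equation}
\label{power}
G^{\circ k}=G^k/\{(z_1,\dots,z_k)\in [G,G]^k \mid z_1\cdots z_k=1\}.
\end{equation}
Our main result says that the projectivity of the large Heisenberg groups is an instance of
a general phenomenon. The commutator form of $G$, and the meaning of ``polarizable'', are
given in Definitions \ref{form} and \ref{pol}.

\begin{theorem}
\label{A}
For every $b\ge 1$ there is an even integer $k(b)$ with the following property. Let $G$ be a
finitely generated 2-step nilpotent group with $b_1(G)=b$, and let $k\ge k(b)$.
\begin{enumerate}
\item \label{even} If $k$ is even, then $G^{\circ k}$ is projective.
\item \label{all} If the commutator form of $G$ is polarizable, then $G^{\circ k}$ is
projective for odd $k$ as well.
\end{enumerate}
\end{theorem}

Part \eqref{even} needs no formality or Hodge-theoretic hypothesis on $G$. It applies for
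instance to free 2-step nilpotent groups. The parity condition is necessary when $b$ is odd,
since $b_1(G^{\circ k})=kb$.

Theorem \ref{A} follows from a stronger statement, in which a fixed number of copies of $G$
absorbs a polarizable summand of any size.

\begin{theorem}
\label{B}
Let $\beta:\wedge^2V\to Z$ be a surjective form with $\dim V=b$, and let
$\beta_0:\wedge^2V_0\to Z$ be a polarizable form. Then every finitely generated 2-step
nilpotent group with commutator form $\beta_0\oplus\beta^{\oplus k(b)}$ is projective.
\end{theorem}

For a unital ring $R$, let $\HH_k(R)$ be the set $R^k\times R^k\times R$ with the product
$(x,y,z)(x',y',z')=(x+x',y+y',z+z'+\sum x_iy'_i)$.

\begin{corollary}
\label{lattices}
The following groups are projective.
\begin{enumerate}
\item \label{ring} The groups $\HH_k(R)$ with $k\ge k(2r)$, where $R$ is a commutative ring
with additive group $\Z^r$. For even $k$, commutativity is not needed.
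\item \label{cq} For $k\ge k(4)$, all lattices in the complex Heisenberg group $\HH_k(\C)$,
and all lattices in the quaternionic Heisenberg group $\mathbb{H}^k\oplus\Imag\mathbb{H}$.
\end{enumerate}
\end{corollary}

We are not aware of any earlier example of a K\"ahler lattice in the two families of
Part \eqref{cq}.

Without repeated summands the answer is quite different. Let $\Lambda$ be a subgroup of rank
$\rho$ of the center $\Z^d$ of $\HH_1^d$. The coordinate functions on $\Z^d$ restrict to
vectors $p_1,\dots,p_d\in\Hom(\Lambda,\Q)\cong\Q^\rho$.

\begin{theorem}
\label{ell}
Let $G=\HH_1^d/\Lambda$, with $d\ge 2$.
\begin{enumerate}
\item \label{nec} If $G$ is K\"ahler, then $p_1,\dots,p_d$ are pairwise linearly independent,
and they are all isotropic for some real quadratic form of signature $(1,\rho-1)$.
\item \label{suf} If these conditions hold and $\rho\le 67$, then $G$ is projective.
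\end{enumerate}
\end{theorem}

In other words, the $p_j$ must define distinct points on an ellipsoid in
$\PP^{\rho-1}(\R)$. Since $G$ is rationally abelian when $\rho=d$, this settles all cases
with $d\le 68$. The number $67$ comes from the rank of an elliptic curve over $\C(t)$ found by
Shioda, and we do not know whether the restriction can be removed. Example \ref{six}
describes a family of $1$-formal groups, indexed by six points in the plane, whose K\"ahler
members are exactly those which fail to be $2$-formal.

The varieties in Theorem \ref{B} parametrize ordered divisors on a moving curve; they are
constructed in Section \ref{sect:moving}. They are relatives of the Galois closures of
generic projections studied by Moishezon--Teicher \cite{MT}. Liedtke \cite{L1,L2} found that
central extensions by $H_2$ occur as quotients of the fundamental groups of (the affine parts
of) such closures. Amram--Teicher--Vishne \cite{ATV} computed one example and obtained a
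nilpotent group, and Bastianelli--Pirola--Stoppino \cite{BPS} used Galois closures to produce
kernels of cup products. Our construction differs in two respects. There is enough room to
bound the fundamental group from above, and an auxiliary surface allows us to prescribe the
central extension. The signature condition in Theorem \ref{ell} comes from the Hodge index
theorem; it also governs the homology classes of surfaces in $(\PP^1)^d$, see \cite{HH}.

\section{Commutator forms}
\label{sect:forms}

Cohomology has rational coefficients, unless otherwise stated, and $\NS$ denotes the rational
N\'eron--Severi group.

\begin{definition}
\label{form}
A \textit{form} is a linear map $\beta:\wedge^2V\to Z$, where $V$ and $Z$ are finite
dimensional $\Q$-vector spaces. Its \textit{characteristic subspace} is
$K=\{\zeta\circ\beta\mid\zeta\in Z^*\}\subseteq\wedge^2V^*$. The \textit{sum} of two forms
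with the same target is the form on $V\oplus V'$ given by
\[
(\beta\oplus\beta')(v+v',w+w')=\beta(v,w)+\beta'(v',w').
\]
The \textit{commutator form} of a finitely generated 2-step nilpotent group $G$ is the
surjective form $\wedge^2H_1(G,\Q)\to[G,G]\otimes\Q$ induced by the commutator.
\end{definition}

A surjective form is determined up to isomorphism by the pair $(V,K)$. If $G$ has commutator
form $\beta$, then its Malcev Lie algebra is $V\oplus Z$ with bracket $\beta$, and $K$ is the
kernel of the cup product $\wedge^2H^1(G)\to H^2(G)$. The commutator form of $G^{\circ k}$ is
$\beta^{\oplus k}$.

\begin{lemma}
\label{comm}
Let $G$ and $G'$ be finitely generated 2-step nilpotent groups with isomorphic commutator
forms. If $G'$ is projective, so is $G$.
\end{lemma}

\begin{proof}
Products and finite index subgroups of projective groups are projective, and so are finite
groups \cite{Se}. We may therefore assume that $G'$ is torsion-free. Let $\overline G$ be the
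quotient of $G$ by its finite torsion subgroup. Both $G'$ and $\overline G$ lie in the rational
Malcev group $\exp(V\oplus Z)$, and every element of this group has a power in $G'$. The
automorphism $\exp(v+z)\mapsto\exp(v)^m\exp(z)^{m^2}$ sends a finite generating set of
$\overline G$ into $G'$, if $m$ is sufficiently divisible. The image of $\overline G$ has finite
index in $G'$, since the ranks agree. Hence $\overline G$ is projective. Finally, $G$ is
residually finite, so it has finite index in the product of $\overline G$ with a finite group.
\end{proof}

\begin{definition}
\label{pol}
A form is \textit{polarizable} if there are an abelian variety $A$ and an isomorphism
$V\cong H_1(A,\Q)$ under which $K\subseteq\NS(A)$. We allow $V=0$.
\end{definition}

Clearly, sums of polarizable forms are polarizable.

\begin{lemma}
\label{J}
Assume there are $J\in\End(V)$ and $c\in\Q_{>0}$ such that $J^2=-c$ and
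$\beta(Jv,Jw)=c\,\beta(v,w)$. Then $\beta$ is polarizable. In particular,
$\beta\oplus\beta$ is polarizable for every form $\beta$.
\end{lemma}

\begin{proof}
A basis of $V$ over $\Q(J)$ identifies $V$, with the complex structure $J/\sqrt c$ on
$V\otimes\R$, with the homology of a power of an elliptic curve. The elements of $K$ are
rational and of type $(1,1)$. For $\beta\oplus\beta$, take $J(v,w)=(-w,v)$.
\end{proof}

The next lemma will identify the fundamental groups of our varieties. Note that if a group
$\Delta$ has a normal free abelian subgroup $\Delta'$ of finite rank and finite index, and
$V=\Delta'\otimes\Q$, then $H^2(\Delta)$ is the space of $\Delta$-invariants in $\wedge^2V^*$.

\begin{lemma}
\label{rec}
Let $\Delta$ and $V$ be as above, and let $\phi:\Pi\to\Delta$ be an epimorphism with kernel
$N$. Assume that $N$ is a central subgroup of a finitely generated normal subgroup $\Pi_0$ of
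$\Pi$, that $H^1(\Pi_0)=0$, and that $H^2(\Delta)\to H^2(\phi(\Pi_0))$ is onto. Then $\Pi$ has a
finitely generated 2-step nilpotent subgroup of finite index, with first rational homology
$V$ and characteristic subspace $\Ker(H^2(\Delta)\to H^2(\Pi))$.
\end{lemma}

\begin{proof}
The group $\phi(\Pi_0)$ is finitely presented, so $N$ is finitely generated as a normal
subgroup of $\Pi_0$. Being central, it is a finitely generated abelian group. Since
$H^1(\Pi_0)=0$, the transgression $\Hom(N,\Q)\to H^2(\phi(\Pi_0))$ is injective. It is
$\Pi$-equivariant, and $\Pi$ acts trivially on the target, which is a quotient of $H^2(\Delta)$.
Hence $\Pi$ acts trivially on $N\otimes\Q$. Every class in $H^1(\Pi)$ vanishes on $\Pi_0$, hence
on $N$. The five-term sequence of $\phi$ thus gives an exact sequence
\[
0\longrightarrow\Hom(N,\Q)\overset{\tau}{\longrightarrow}H^2(\Delta)\longrightarrow H^2(\Pi).
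\]

The group $\Pi$ is virtually polycyclic, so it has a torsion-free subgroup $\Pi'$ of finite
index with $\phi(\Pi')\subseteq\Delta'$. The group $N\cap\Pi'$ embeds in $N\otimes\Q$, hence it
is central in $\Pi'$. By naturality, $\tau$ is, up to sign, the transpose of the commutator map
$\wedge^2V\to N\otimes\Q$ of $\Pi'$. This map is onto, because $\tau$ is injective, and the
claim follows.
\end{proof}

\section{Ordered divisors on moving curves}
\label{sect:moving}

We will use three standard facts about smooth connected complex varieties.

\begin{itemize}
\item[(F1)] If $W'\subseteq W$ is a dense Zariski open set, then $\pi_1(W')\to\pi_1(W)$ is onto.
It is bijective if the complement has codimension at least $2$. Hence a rational map from $W$
to a projective variety induces a homomorphism of fundamental groups.
\item[(F2)] Let $f:W\to U$ be a morphism with connected general fiber $F$, such that every
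fiber contains a point where $f$ is smooth. Then
$\pi_1(F)\to\pi_1(W)\to\pi_1(U)\to 1$ is exact \cite[Lemma 1.5]{N}.
\item[(F3)] Pull-back by a surjective projective morphism is injective on cohomology. The
natural map $H^2(\pi_1(W))\to H^2(W)$ is also injective.
\end{itemize}

Throughout this section $S$ is a smooth projective surface whose fundamental group $\Gamma$ has
finite abelianization. We fix a very ample divisor $L$ and pairwise disjoint smooth irreducible
curves $D_1,\dots,D_s$ on $S$.

\begin{prop}
\label{main}
There is an integer $n$, depending only on $S$, $L$ and the curves $D_j$, with the following
property. For every smooth projective surface $Y$ and very ample divisors $M_1,\dots,M_s$ on
$Y$, there are a smooth connected projective variety $X$ and a morphism
$(q_0,q_1,\dots,q_n):X\to Y\times S^n$ such that the following hold. Set $\Pi=\pi_1(X)$ and
$\Pi_0=\Ker(\Pi\to\pi_1(Y))$.
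\begin{enumerate}
\item \label{m1} The image of $\Pi$ in $\pi_1(Y)\times\Gamma^n$ has finite index. It maps onto
$\pi_1(Y)\times\Gamma\times\Gamma$, for any choice of two factors of $\Gamma^n$.
\item \label{m2} The kernel $N$ of $\Pi\to\pi_1(Y)\times\Gamma^n$ is central in $\Pi_0$. The
group $\Pi_0$ is finitely generated, and $H^1(\Pi_0)=0$.
\item \label{m3} Let $\omega_0\in H^2(Y)$ and $\omega_1,\dots,\omega_n\in H^2(\Gamma)$. Then
$\sum_{i=0}^nq_i^*\omega_i=0$ if and only if $\omega_1,\dots,\omega_n$ are equal to one class
$\omega$, and
\[
\omega\cdot L=0,\qquad \omega_0=\sum_j(\omega\cdot D_j)\,M_j .
\]
\end{enumerate}
\end{prop}

We begin by choosing $n$. On each $D_j$ fix a two-dimensional linear system
$\mathfrak d_j\cong\PP^2$ whose general member is reduced. Fix a point $o\in S$ outside the
curves $D_j$, and set $\ell=1+\sum\deg\mathfrak d_j$. Embed $S$ by $L$, and choose
$e\ge\ell+5$ such that the hypersurfaces of degree $e$ cut out the complete linear system of
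$H:=eL$. Every finite subscheme of $S$ of length at most $e+1$ imposes independent conditions
on $|H|$. By a theorem of Benoist \cite{Be}, the hypersurfaces of degree $e\ge2$ which do not
cut an integral curve on a given smooth surface form a closed set of codimension at least
$e-1$. So the non-integral members of $|H|$ have codimension at least $\ell+4$. Let $g$ be
the arithmetic genus of the curves in $|H|$, and choose an integer $a$ such that
\begin{equation}
\label{n}
n:=aH^2-\ell\ge 6g+3.
\end{equation}

Now let $Y$ and the $M_j$ be given. A general projection gives a finite surjective morphism
$Y\to\mathfrak d_j$ which pulls back the class of a line to $M_j$. For $y\in Y$, let
$\Xi_y\subset S$ be the disjoint union of $o$ and of the divisors on $D_1,\dots,D_s$ which
correspond to $y$. These are the fibers of a subscheme $\Xi\subset Y\times S$, finite and flat
of degree $\ell$ over $Y$. Each $\Xi_y$ is locally contained in a smooth curve, and the general
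one is reduced. Set $T=Y\times\PP^1$.

\begin{lemma}
\label{family}
There is a morphism $T\to|H|$, $t=(y,u)\mapsto C_t$, which maps each $\{y\}\times\PP^1$
isomorphically onto a pencil, such that:
\begin{enumerate}
\item every $C_t$ is integral and contains $\Xi_y$, and the general $C_t$ is smooth;
\item the open set $T^\circ$ of those $t$ for which $C_t$ is smooth at all points of $\Xi_y$
has complement of codimension at least $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spaces of sections of $H$ vanishing on $\Xi_y$ form a subbundle $\mathcal E$ of corank
$\ell$ in $H^0(S,H)\otimes\OO_Y$. Consider three closed conical subsets of its total space.

The sections which do not define an integral curve, including the zero sections, have
codimension at least $4$. The sections which do not define a smooth curve have codimension at
least $1$. Indeed, when $\Xi_y$ is reduced, a singularity imposes three conditions at a point
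outside $\Xi_y$, and two at a point of $\Xi_y$. Finally, the sections which are singular at some
point of $\Xi_y$ have codimension at least $2$. This is true in the fibers where $\Xi_y$ is
reduced, and in the other fibers the codimension is at least $1$, because $\Xi_y$ lies locally
on a smooth curve.

Twist $\mathcal E$ by a line bundle so that it becomes globally generated, and let
$\sigma_0,\sigma_1$ be general sections. Define $C_{(y,u)}$ by
$u_0\sigma_0(y)+u_1\sigma_1(y)=0$. For fixed $(y,u)$, the left side is a surjective linear
function of $(\sigma_0,\sigma_1)$. By a dimension count, the three subsets above pull back to
subsets of $T$ of codimension at least $4$, $1$ and $2$. The first one is empty, since
$\dim T=3$.
\end{proof}

Let $\mathcal F$ be a torsion-free sheaf of rank one on $C_t$. By Serre duality,
$H^1(\mathcal F)=0$ as soon as $\chi(\mathcal F)\ge g$. In particular, line bundles of degree
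at least $2g$ on $C_t$ are globally generated and have no $H^1$. It also follows that the
sections of $\OO_{C_t}(aH)$ vanishing on $\Xi_y$ form a vector bundle on $T$. Let $P\to T$ be
its bundle of lines. Over $t\in T^\circ$, the fiber of $P$ is the complete linear system of the
line bundle
\[
\mathcal M_t=\OO_{C_t}(aH-\Xi_y),\qquad \deg\mathcal M_t=n .
\]

Call a subset $I\subseteq\{1,\dots,n\}$ \textit{admissible} if its complement $I^c$ has at
least $2g+1$ elements. For such $I$, define
\begin{align*}
U_I&=\{(t,(x_i)_{i\in I})\mid t\in T^\circ,\ x_i\in C_t^{\rm sm}\},\\
W_I&=\{(t,x_1,\dots,x_n)\mid t\in T^\circ,\ x_i\in C_t^{\rm sm},\
\textstyle\sum x_i\in|\mathcal M_t|,\\
&\hspace{11em}\text{the $x_j$ with $j\in I^c$ are distinct}\}.
\end{align*}
Here $C_t^{\rm sm}$ is the smooth locus. The variety $U_I$ is smooth and connected. The linear
systems $|\mathcal M_t(-\sum_{i\in I}x_i)|$ form a projective bundle over $U_I$. The reduced
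divisors supported in $C_t^{\rm sm}$ form an open set in this bundle, which meets every fiber,
and $W_I$ is the finite \'etale cover obtained by ordering them. Hence $W_I\to U_I$ is smooth
and surjective. When $C_t$ is smooth the linear system is very ample, so the monodromy of its
general member is the full symmetric group \cite[Chapter III, \S1]{ACGH}. Thus the general
fiber of $W_I\to U_I$ is connected, and $W_I$ is smooth and connected.

The variety $W:=W_\emptyset$ is a dense open subset of every $W_I$, and it is a principal
$\Sn$-cover of an open subset of $P$. \textit{We define $X$ to be an $\Sn$-equivariant
projective resolution of the closure of $W$ in $P\times S^n$, which is an isomorphism over $W$.}

\begin{lemma}
\label{U}
The natural map $\pi_1(U_I)\to\pi_1(Y)\times\Gamma^I$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $t=(y,u)$ be general, and $C=C_t$. We have $\pi_1(T^\circ)=\pi_1(Y)$, so (F2) gives an exact
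sequence
\[
\pi_1(C)^I\longrightarrow\pi_1(U_I)\longrightarrow\pi_1(Y)\longrightarrow 1 .
\]
The map $\pi_1(C)\to\Gamma$ is onto, by the Lefschetz theorem. It is therefore enough to show
that each factor $\pi_1(C)$ maps to $\pi_1(U_I)$ through $\Gamma$.

Since $y$ is general, $\{y\}\times\PP^1\subset T^\circ$. Consider the smooth connected surface
$S_y=\{(u',x)\mid x\in C_{(y,u')}^{\rm sm}\}$. The projection $S_y\to S$ is an isomorphism over
the complement of a finite set, made of the base points of the pencil and the singular points
of its members. So $\pi_1(S_y)=\Gamma$, by (F1). Now the inclusion
$x\mapsto(t,o,\dots,x,\dots,o)$ of a factor $C$ in $U_I$ extends to $S_y$, by the same formula.
\end{proof}

Fix a general base point $(t,x_1,\dots,x_n)\in W$. For $I$ admissible, let $\Phi_{I^c}$ be the
fiber of $W_I\to U_I$ through this point. It consists of the ordered reduced divisors on $C_t$
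which are linearly equivalent to $\sum_{j\in I^c}x_j$. Set
\[
N_I=\Ker\big(\Pi\to\pi_1(Y)\times\Gamma^I\big),
\]
so that $N_\emptyset=\Pi_0$.

\begin{lemma}
\label{commute}
If $I$ is admissible, then $\Pi\to\pi_1(Y)\times\Gamma^I$ is onto, and $N_I$ is the image of
$\pi_1(\Phi_{I^c})$. If $I^c$ is admissible too, then $[N_I,N_{I^c}]=1$.
\end{lemma}

\begin{proof}
By (F1), the birational map $W_I\dashrightarrow X$ induces a surjection $\pi_1(W_I)\to\Pi$. By
(F2) and Lemma \ref{U}, the composite $\pi_1(W_I)\to\pi_1(Y)\times\Gamma^I$ is onto, with kernel
the image of $\pi_1(\Phi_{I^c})$. This proves the first claim.

Concatenation of divisors maps $\Phi_I\times\Phi_{I^c}$ both to $W_I$ and to $W_{I^c}$. The two
maps agree on the dense open set of pairs of disjoint divisors, which they send to $W$. Hence
they induce the same homomorphism $\pi_1(\Phi_I)\times\pi_1(\Phi_{I^c})\to\Pi$. The images of the
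two factors are $N_{I^c}$ and $N_I$, so these groups commute.
\end{proof}

{\bf Proof of Proposition \ref{main}.}
By \eqref{n}, we may split $\{1,\dots,n\}$ into three sets $I_1,I_2,I_3$, each with at least
$2g+1$ elements. These sets and their complements are admissible. Lemma \ref{commute}, applied
to $I_\mu\cup I_\nu$, shows that $N_{I_\mu}$ maps onto $\Gamma^{I_\nu}$ for $\mu\ne\nu$.

\eqref{m1} Given $\gamma,\gamma'\in\Gamma^{I_3}$, lift them to $N_{I_1}$ and $N_{I_2}$
respectively. The commutator of the lifts has image $[\gamma,\gamma']$ in $\Gamma^{I_3}$, and
trivial image in all other factors. By symmetry, the image of $\Pi_0$ contains
$[\Gamma,\Gamma]^n$, which has finite index in $\Gamma^n$. Since $\Pi$ maps onto $\pi_1(Y)$, the
first claim follows. The second is Lemma \ref{commute} for $|I|=2$.

\eqref{m2} The group $N_{I_2}$ maps onto $\Gamma^{I_1}=\Pi_0/N_{I_1}$, so
$\Pi_0=N_{I_1}N_{I_2}$. On the other hand, $N\subseteq N_{I_1^c}\cap N_{I_2^c}$. By Lemma
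\ref{commute}, $N$ is central in $\Pi_0$.

Let $F$ be the fiber of $X\to T$ over $t$. It is a smooth connected projective variety, with an
action of $\Sn$, and it contains $\Phi_{\{1,\dots,n\}}$ as a dense open set. By Lemma
\ref{commute}, $\Pi_0$ is the image of $\pi_1(F)$. Hence $\Pi_0$ is finitely generated, and
$H^1(\Pi_0)\subseteq H^1(F)$. This subspace is $\Sn$-stable, because $\Sn$ acts on the pair
$(X,F)$.

Take $\chi\in H^1(\Pi_0)$ and a transposition $\sigma$. Choose $I$ containing the two indices
moved by $\sigma$, such that $I$ and $I^c$ are admissible. On $\Phi_I\times\Phi_{I^c}$, the map
$\sigma$ acts only on the first factor. Therefore $\sigma^*\chi-\chi$ vanishes on
$\pi_1(\Phi_{I^c})$, that is, on $N_I$. It then comes from $H^1(\Gamma^I)=0$. So $\chi$ is
$\Sn$-invariant. But $F$ is generically a Galois $\Sn$-cover of the projective space
$|\mathcal M_t|$. An invariant holomorphic $1$-form on $F$ is a multiple of the pull-back of its
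trace, which is zero. By Hodge theory, $\chi=0$.

\eqref{m3} Assume $\sum_{i=0}^n q_i^*\omega_i=0$, and let $I=\{i,j\}\subset\{1,\dots,n\}$. Apply
the transposition of $i$ and $j$, and subtract. We get $q_i^*\eta-q_j^*\eta=0$, where
$\eta=\omega_i-\omega_j$. The preimage of $U_I$ under $X\to T\times S^I$ is open in $X$, and it
is projective and surjective over $U_I$. By (F3) and Lemma \ref{U}, the same relation holds in
$H^2(\pi_1(Y)\times\Gamma^I)$. Hence $\eta=0$.

It remains to compute $\sum_{i=1}^nq_i^*\omega$, for $\omega\in H^2(\Gamma)$. The family of curves
$C_t$ is a divisor in $T\times S$, of class $H+\theta$ with $\theta\in H^2(T)$. Let
$h=c_1(\OO_P(1))$. The zero scheme $\mathcal D\subset P\times S$ of the tautological section on
the curves $C_t$ has class $(H+\theta)(aH+h)$. Viewed as a correspondence from $S$ to $P$, it
sends $\omega$ to $(\omega\cdot H)(h+a\theta)$. Similarly, the correspondence $\Xi$ sends $\omega$
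to $\sum_j(\omega\cdot D_j)M_j\in H^2(Y)$.

Since all $C_t$ are integral, $\mathcal D$ is finite and flat over $P$. Its pull-back to
$X\times S$ is, as a cycle, the sum of the pull-back of $\Xi$ and of the graphs of
$q_1,\dots,q_n$. Indeed, this holds over $W$, and all components of both cycles dominate $X$.
Consequently, $q_0^*\omega_0+\sum_{i=1}^nq_i^*\omega$ is the pull-back of the class
\begin{equation}
\label{class}
\omega_0-\sum_j(\omega\cdot D_j)M_j+(\omega\cdot H)(h+a\theta)\in H^2(P)=H^2(T)\oplus\Q h .
\end{equation}
By (F3), it vanishes if and only if \eqref{class} does. This gives the stated conditions.
\hfill$\square$

\section{Projectivity of central powers}
\label{sect:powers}

We now choose the surface $S$. Let $E=\C/\Z[i]$ and $A=E^b$. The group $\mu_4$ acts on $A$ by
scalars, and $\Gamma=\Z[i]^b\rtimes\mu_4$ has finite abelianization. The space
$H^2(\Gamma)=H^2(A)^{\mu_4}$ consists of the alternating $\Q$-bilinear forms on $\Q(i)^b$ which
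are invariant under multiplication by $i$. They are of type $(1,1)$. For such a form, set
\[
\tr\omega=\sum_{\nu=1}^b\omega(e_\nu,ie_\nu),
\]
where $e_1,\dots,e_b$ is the standard basis. Up to a nonzero constant, $\tr\omega$ equals
$\omega\cdot\Theta^{b-1}$, where $\Theta$ is the product polarization of $A$.

\begin{lemma}
\label{S}
There are a smooth projective surface $S$ with $\pi_1(S)=\Gamma$, a very ample divisor $L$, and
pairwise disjoint smooth irreducible curves $D_1,\dots,D_s$ on $S$, such that:
\begin{enumerate}
\item \label{s1} the linear forms $\omega\mapsto\omega\cdot D_j$ span the dual of $H^2(\Gamma)$;
\item \label{s2} on $H^2(\Gamma)$, both $\omega\cdot L$ and $\sum_j\omega\cdot D_j$ are nonzero
multiples of $\tr\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a simply connected smooth projective surface with a free action of $\mu_4$
\cite{Se}, and let $\kappa$ be an invariant ample class on $B$. The smooth projective variety
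$(A\times B)/\mu_4$ has fundamental group $\Gamma$. A multiple of $\Theta+\kappa$ descends to a
very ample class $L'$ on it. Let $S'$ be a smooth surface which is a complete intersection of
members of $|L'|$. Then $\pi_1(S')=\Gamma$ and $H^2(\Gamma)\subseteq\NS(S')$. On $S'$, the number
$\omega\cdot L'$ is a fixed positive multiple of $\omega\cdot(\Theta+\kappa)^{b+1}$, hence of
$\omega\cdot\Theta^{b-1}$.

Choose very ample classes which span $\NS(S')$ and whose sum is a multiple of $L'$, and take a
general curve in each of them. These curves satisfy \eqref{s1}, since the intersection form on
$\NS(S')$ is nondegenerate. Let $S$ be the blow-up of their intersection points, and $D_j$ their
strict transforms. For $L$ take a large multiple of $mL'-\mathcal X$, where $\mathcal X$ is the
exceptional divisor and $m\gg0$. The classes in $H^2(\Gamma)$ are orthogonal to the exceptional
curves, so both properties hold.
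\end{proof}

These data depend only on $b$. Let $n$ be the integer attached to them by Proposition
\ref{main}, and define $k(b)=2n$.

\medskip
{\bf Proof of Theorem \ref{B}.}
A basis of $V$ identifies $V\oplus V$ with $\Q(i)^b$, by $(v,w)\mapsto v+iw$. For
$\zeta\in Z^*$, the form $\omega_\zeta=\zeta\circ(\beta\oplus\beta)$ is invariant under $i$, and
$\omega_\zeta(e_\nu,ie_\nu)=0$ for all $\nu$. Since $\beta$ is onto, $\zeta\mapsto\omega_\zeta$
embeds $Z^*$ in $\Ker(\tr)\subset H^2(\Gamma)$. Let $K$ be the image.

Write $V_0=H_1(A_0,\Q)$, as in Definition \ref{pol}. Take $m\ge\max(2,\dim H^2(\Gamma))$, and let
$Y$ be a smooth surface which is a complete intersection of very ample divisors in
$A_0\times(\PP^2)^m$. Then $\pi_1(Y)=\pi_1(A_0)$, and $H^2(A_0)\oplus\Q^m$ injects into $H^2(Y)$.
Choose a linear map
\[
\psi=(\psi',\psi''):\Ker(\tr)\longrightarrow\NS(A_0)\oplus\Q^m\subseteq\NS(Y)
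\]
such that $\psi'(\omega_\zeta)=\zeta\circ\beta_0$ for all $\zeta$, and $\Ker\psi''=K$.

By Lemma \ref{S}\eqref{s1}, we can write $\psi(\omega)=\sum_j(\omega\cdot D_j)m_j$, with
$m_j\in\NS(Y)$. Pick an integer $c>0$ such that all $c^2m_j$ are classes of divisors. Pick a
divisor $M$ so ample that all $M_j=c^2m_j+M$ are very ample. By Lemma \ref{S}\eqref{s2},
\begin{equation}
\label{psi}
\sum_j(\omega\cdot D_j)M_j=c^2\psi(\omega),\qquad\text{for }\omega\in\Ker(\tr).
\end{equation}

Apply Proposition \ref{main}, and let $\Delta$ be the image of $\Pi$ in $\pi_1(A_0)\times\Gamma^n$.
By Part \eqref{m1}, $\Delta$ is an extension of a subgroup of $\mu_4^n$ by a lattice in
$V_0\oplus V^{2n}$, and this subgroup maps onto the product of any two factors of $\mu_4^n$.
Taking invariants in $\wedge^2(V_0\oplus V^{2n})^*$, we find
\[
H^2(\Delta)=H^2(A_0)\oplus H^2(\Gamma)^{\oplus n}.
\]
For the same reason, the second cohomology of the image of $\Pi_0$ is $H^2(\Gamma)^{\oplus n}$.
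Together with Part \eqref{m2}, this shows that Lemma \ref{rec} applies.

By Part \eqref{m3} and \eqref{psi}, the kernel of $H^2(\Delta)\to H^2(\Pi)\subseteq H^2(X)$
consists of the elements $(\omega_0,\omega,\dots,\omega)$ with $\tr\omega=0$ and
$\omega_0=c^2\psi(\omega)$. Since $\omega_0\in H^2(A_0)$, this forces $\psi''(\omega)=0$. So the
kernel is
\[
\{(c^2\zeta\circ\beta_0,\ \omega_\zeta,\dots,\omega_\zeta)\mid\zeta\in Z^*\}.
\]
Thus a finite index subgroup of $\Pi$ is 2-step nilpotent, with commutator form
$c^2\beta_0\oplus\beta^{\oplus2n}$. This subgroup is projective. After rescaling $V_0$ by $c$, the
theorem follows from Lemma \ref{comm}. \hfill$\square$

\medskip
{\bf Proof of Theorem \ref{A}.}
Let $\beta$ be the commutator form of $G$, and set $\beta_0=\beta^{\oplus(k-k(b))}$. This form is
polarizable in both cases; in the first one, use Lemma \ref{J}. Now apply Theorem \ref{B}.
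\hfill$\square$

\section{Heisenberg groups and their central products}
\label{sect:heis}

{\bf Proof of Corollary \ref{lattices}.}
\eqref{ring} We have $\HH_k(R)=\HH_1(R)^{\circ k}$, and the commutator form of $\HH_1(R)$ is
$\beta((x,y),(x',y'))=xy'-x'y$, on $(R\otimes\Q)^2$. If $R$ is commutative, it is invariant under
$J(x,y)=(-y,x)$. Apply Lemma \ref{J} and Theorem \ref{A}.

\eqref{cq} Let $(V,K)$ be the pair attached to the lattice. By Theorem \ref{B}, it is enough to
show that the commutator form is $\beta^{\oplus k}$, with $\beta$ polarizable on a space of
dimension $4$. In both cases the nonzero elements of $K$ are nondegenerate. So two of them,
$\alpha$ and $\alpha'$, define $\theta\in\End(V)$ by $\alpha'(v,w)=\alpha(\theta v,w)$. Let $D$ be
the $\Q$-algebra generated by these operators, and fix $0\ne\alpha\in K$.

In the complex case $D\otimes\R=\C$, so $D$ is an imaginary quadratic field. We have
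$\alpha(\theta v,w)=\alpha(v,\theta w)$ for $\theta\in D$. Hence
$\alpha=\operatorname{Tr}_{D/\Q}\Omega$, for a $D$-bilinear symplectic form $\Omega$, and
$K=\{\operatorname{Tr}_{D/\Q}(\theta\Omega)\mid\theta\in D\}$. A symplectic basis shows that the
commutator form is that of $\HH_k(\OO_D)$, which was treated above.

In the quaternionic case, $K\otimes\R$ consists of the forms $\langle\lambda v,w\rangle$ with
$\lambda\in\Imag\mathbb H$, where $\langle\,,\rangle$ is the Euclidean product on $\mathbb H^k$.
So $D\otimes\R=\mathbb H$, and $D$ is a definite quaternion algebra. Let $\alpha$ correspond to
$\lambda$. The operators $\lambda^{-1}\lambda'$, $\lambda'\in\Imag\mathbb H$, form a rational
subspace of $D\otimes\R$, whose orthogonal complement is $\R\lambda$. After rescaling
$\langle\,,\rangle$, we may thus assume $\lambda\in D$. Then
$\langle v,w\rangle=\alpha(\lambda^{-1}v,w)$ is rational on $V$. It is the real part of a positive
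definite Hermitian form over $D$, whose imaginary part is the commutator form. A positive definite
rational quadratic form of rank at least $4$ represents every positive rational number. Applied
to the norm of $D$, this gives an orthonormal basis of $V$. So the commutator form is
$\beta^{\oplus k}$, where $\beta(v,w)=\Imag(v\bar w)$ on $D$. Lemma \ref{J} applies to $\beta$, with
$J$ the right multiplication by a nonzero pure quaternion. \hfill$\square$

\medskip
We turn to the groups $G=\HH_1^d/\Lambda$. The space $V^*=H^1(G)$ has a basis
$x_1,y_1,\dots,x_d,y_d$, and
\begin{equation}
\label{K}
K=\Big\{\sum a_j\,x_jy_j\ \Big|\ a\in\mathcal R\Big\},\qquad
\mathcal R=\Big\{a\in\Q^d\ \Big|\ \sum a_jp_j=0\Big\}.
\end{equation}
Multiplying the $p_j$ by nonzero rational numbers does not change the isomorphism type of $(V,K)$.

\medskip
{\bf Proof of Theorem \ref{ell}, Part \eqref{nec}.}
Let $G=\pi_1(X)$, with $X$ compact K\"ahler. We use real coefficients. The Hodge structure gives an
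action of the circle on $V^*$, which preserves $K$.

Let $\lambda_j$ be the linear form $a\mapsto a_j$ on $K\cong\mathcal R$. Divide the indices with
$\lambda_j\ne0$ into blocks $B$, according to proportionality, and write $\lambda_j=c_j\lambda_B$ for
$j\in B$. Let $V_B^*$ be the span of the $x_j,y_j$ with $j\in B$, and
$\omega_B=\sum_{j\in B}c_jx_jy_j$. The elements of $K$ are the sums $\sum_B\lambda_B(a)\omega_B$.

The elements of $K$ of non-maximal rank form the union of the hyperplanes $\Ker\lambda_B$. The circle
is connected, so it preserves each of them. The smallest subspace $U\subseteq V^*$ with
$K\subseteq\wedge^2U$ is $\bigoplus V_{B'}^*$, and the corresponding subspace for $\Ker\lambda_B$ is
$\bigoplus_{B'\ne B}V_{B'}^*$. Taking intersections, we see that every $V_B^*$ is stable under the
circle. So is the line $\R\omega_B$, which is the projection of $K$ to $\wedge^2V_B^*$. Hence
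$\omega_B$ is of type $(1,1)$.

Diagonalize each $\omega_B$, and choose a stable complement of $\bigoplus V_B^*$. We obtain a basis
$\eta_1,\dots,\eta_d$ of holomorphic $1$-forms, and nonzero real multiples $u_j$ of
$i\eta_j\wedge\bar\eta_j$, such that $\omega_B=\sum_{j\in B}c_ju_j$. Then
$K=\{\sum a_ju_j\mid a\in\mathcal R\}$. Since $K$ is the kernel of the cup product,
$p_j\mapsto[u_j]$ extends to a linear embedding $\R^\rho\to H^{1,1}(X,\R)$.

As $K$ is of type $(1,1)$, we have $\eta_j\wedge\eta_k\ne0$ on $X$, for $j\ne k$. In particular
$m=\dim X\ge2$. Let $\kappa$ be a K\"ahler class, and $q(u,u')=\int_Xuu'\kappa^{m-2}$. Then
$q(u_j,u_j)=0$, and $q(u_j,u_k)\ne0$ for $j\ne k$. So the $p_j$ are isotropic and pairwise
independent, and $\R^\rho$ contains a positive vector. By the Hodge index theorem, $q$ has signature
$(1,\rho-1)$ on $\R^\rho$. \hfill$\square$

\medskip
For the converse we first realize the vectors $p_j$ by pencils.

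\begin{lemma}
\label{pencils}
Assume the conditions of Theorem \ref{ell} hold, and $3\le\rho\le67$. After rescaling the $p_j$,
there are a simply connected smooth projective surface $X_0$ and morphisms
$f_1,\dots,f_d:X_0\to\PP^1$ with the following properties. Each $f_j$ has a section and connected
fibers, and is non-constant on the general fiber of $f_k$, for $k\ne j$. The space of linear
relations among the classes of the fibers is $\mathcal R$.
\end{lemma}

\begin{proof}
The quadratic forms vanishing on the $p_j$ form a rational vector space, and the signature condition
is open. So the form may be taken rational. It has infinitely many rational isotropic lines; choose
one which contains no $p_j$. In suitable coordinates on $\Q\oplus\Q^{\rho-2}\oplus\Q$, this line is
spanned by $(0,0,1)$, and the form is $(r,v,r')\mapsto rr'-q(v)$, with $q$ positive definite. After
rescaling, $p_j=(1,v_j,q(v_j))$, where the $v_j$ are distinct.

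Let $E_0$ and $C$ be the smooth projective curves $y^2=x^3+1$ and $w^6=t^{360}+1$. An element
$\zeta\in\mu_6$ acts on them by $(x,y)\mapsto(\zeta^2x,\zeta^3y)$ and $w\mapsto\zeta^{-1}w$. Fix
$c_0\in C$ with $w=0$. Let $\mathcal L$ be the group of equivariant morphisms $C\to E_0$. They all
send $c_0$ to the origin, which is the only fixed point of $\mu_6$ on $E_0$. So the degree is a
positive definite quadratic form on $\mathcal L$. The substitution $(x,y)\mapsto(x/w^2,y/w^3)$
identifies the group of $\C(t)$-points of the elliptic curve $y^2=x^3+t^{360}+1$ with $\mathcal L$.
This group has rank $68$; see Shioda \cite{Sh}, and \cite{CMT}.

We use again that positive definite rational forms of rank at least $4$ represent all positive
rationals. Since $\rho-2\le65$, we can embed $(\Q^{\rho-2},q)$ isometrically in $\mathcal L\otimes\Q$,
one vector of an orthogonal basis at a time. A change of coordinates
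$(r,v,r')\mapsto(r,cv,c^2r')$ clears denominators. We may thus assume that
$p_j=(1,v_j,\deg v_j)$, with distinct $v_j\in\mathcal L$.

Define $\varphi_j:E_0\times C\to E_0$ by $\varphi_j(z,c)=z+v_j(c)$. Its fibers are isomorphic to $C$.
The class of a fiber has three K\"unneth components. They are $[\{pt\}\times C]$, a class in
$H^1(E_0)\otimes H^1(C)$ which is an injective linear function of $v_j$, and
$(\deg v_j)[E_0\times\{pt\}]$. So the space of relations among these classes is $\mathcal R$. For
$k\ne j$, the map $\varphi_j$ is non-constant on the fibers of $\varphi_k$, since $v_j-v_k$ is
non-constant.

Let $X_0$ be the minimal resolution of $(E_0\times C)/\mu_6$, and let $f_j:X_0\to E_0/\mu_6=\PP^1$ be
induced by $\varphi_j$. The curve $E_0\times\{c_0\}$ gives a section of every $f_j$. The rational
cohomology of the quotient injects into that of $E_0\times C$ and into that of $X_0$, so the
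relations among fiber classes are unchanged.

Finally, $X_0\to C/\mu_6=\PP^1$ has a section, coming from $\{0\}\times C$. By (F2), $\pi_1(X_0)$ is
generated by the loops in a fiber $E_0\times\{c\}$. In $E_0\times C$ these loops can be moved to
$E_0\times\{c_0\}$, whose map to the quotient factors through $\PP^1$. Resolving quotient singularities
of a surface does not change its fundamental group, so $\pi_1(X_0)=1$.
\end{proof}

We now pass to an abelian branched cover. For the central extensions which arise from such covers
when the branch curves are ample, compare \cite{PT}.

\medskip
{\bf Proof of Theorem \ref{ell}, Part \eqref{suf}.}
If $\rho=2$, then $d=2$ and $K=0$, and Lemma \ref{comm} applies with $G'=\Z^4$. Assume $\rho\ge3$, and
take $X_0$ as in Lemma \ref{pencils}. Choose general sets $B_j\subset\PP^1$ of four points. The
fibers of $f_j$ over $B_j$ are smooth and irreducible, and the union $\mathcal B$ of all these fibers
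has normal crossings. Let $E_j\to\PP^1$ be the double cover branched along $B_j$, and set
\[
X=X_0\times_{(\PP^1)^d}(E_1\times\dots\times E_d).
\]
This is a smooth connected projective surface, which is a $(\Z/2)^d$-cover of $X_0$ branched along
$\mathcal B$. Let $U=X_0\setminus\mathcal B$, and let $\Pi$ be the quotient of $\pi_1(U)$ by the squares
of all meridians of $\mathcal B$. Then $\pi_1(X)$ has finite index in $\Pi$. Since $X_0$ is simply
connected, $\Pi$ is generated by meridians. In particular, $H^1(\Pi)=0$.

The analogous quotient of $\pi_1(\PP^1\setminus B_j)$ is $\Delta_j=\pi_1(E_j)\rtimes\{\pm1\}$. Every fiber
of $f_j$ over $\PP^1\setminus B_j$ has a component of multiplicity one, and this component is not
contained in $\mathcal B$. By (F2), the map $\Pi\to\Delta_j$ is onto, and its kernel $N_j$ is the image of
the fundamental group of a general fiber of $f_j|_U$. The meridians of $f_j^{-1}(B_j)$ generate $\Delta_j$
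and are trivial in the other $\Delta_k$. So $\Pi$ maps onto $\Delta=\prod\Delta_j$.

Over a small punctured disc around a point of $B_j$, the map $f_j|_U$ is a topologically trivial
fibration. Hence one meridian of the corresponding curve commutes with $N_j$. So do all its
conjugates, because $N_j$ is normal. It follows that $N=\bigcap N_j$ commutes with all meridians, that
is, $N$ is central in $\Pi$.

We may now apply Lemma \ref{rec}, with $\Pi_0=\Pi$. The space $H^2(\Delta)$ has as a basis the
fundamental classes $x_jy_j$ of the curves $E_j$. The image of $x_jy_j$ in $H^2(X)$ is half of the
pull-back of the class of a fiber of $f_j$. The maps $H^2(\Pi)\to H^2(X)$ and $H^2(X_0)\to H^2(X)$ are
injective, so the kernel of $H^2(\Delta)\to H^2(\Pi)$ is the space $K$ from \eqref{K}. Thus a finite index
subgroup of $\pi_1(X)$ is 2-step nilpotent, with the same commutator form as $G$. We conclude by Lemma
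\ref{comm}. \hfill$\square$

\begin{example}
\label{threshold}
For $G=\HH_d$ we have $\rho=d-1$, and the only relation is $p_1+\dots+p_d=0$. For $d=2$ the two vectors
are dependent. For $d=3$ they give three points on a projective line, where a quadric has only two.
For $d=4$ they give four points in general position in the plane, and these lie on an ellipse. We
recover the threshold found in \cite{C} and \cite{CT}.
\end{example}

\begin{example}
\label{six}
Let $d=6$ and $\rho=3$, and assume that no three of the points $p_j\in\PP^2(\Q)$ are collinear. The group
$G$ has rank $15$, and its commutator form is polarizable, by Lemma \ref{J}. By Theorem \ref{ell}, $G$ is
K\"ahler if and only if the six points lie on a conic.

Let us compare this with partial formality. By \cite[Theorem 1.2]{M}, $G$ is $k$-formal exactly when
$H^{\le k+1}(G)$ is generated by $H^1(G)$. The minimal model is $\wedge V^*\otimes\wedge K$, with $K$ in
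degree $1$ and differential given by the inclusion $K\subset\wedge^2V^*$. The differential is injective on
$\wedge^iK$, for $i\ge1$. It is injective on $V^*\otimes K$, since no $x_jy_j$ lies in $K$, and therefore also
on $V^*\otimes\wedge^2K$. So $G$ is always $1$-formal, and it is $2$-formal if and only if
\begin{equation}
\label{obs}
\Ker(\wedge^2V^*\otimes K\to\wedge^4V^*)/\wedge^2K=0 .
\end{equation}

Set $u_j=x_jy_j$, and let $U$ be the span of the $u_j$. No nonzero element of $K$ involves only two
indices, so the kernel in \eqref{obs} is contained in $U\otimes K$. We have
$(U\otimes K)/\wedge^2K=U\cdot K\subset\operatorname{Sym}^2U$, and the kernel of
$\operatorname{Sym}^2U\to\wedge^4V^*$ is spanned by the squares $u_j^2$. Hence the space in \eqref{obs} is the
space of linear relations among $p_1^2,\dots,p_6^2\in\operatorname{Sym}^2\Q^3$. It is nonzero exactly when the
points lie on a conic. In this family, $G$ is K\"ahler if and only if it is not $2$-formal.
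\end{example}

\end{document}
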